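\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}
\title{Grothendieck polynomials, the five vertex model and Luttinger liquid exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-distance expansion of the edge correlation functions of the five vertex model in the plane, for every corner weight $r\ne1$ and every liquid slope, at points whose rows are macroscopically separated. The expansion has the form conjectured by Luther, Peschel and Haldane: it contains infinitely many harmonics, and their exponents vary continuously with the interaction. All exponents and amplitudes are given in closed form. The Cauchy identity for Grothendieck polynomials turns the sum over Bethe states into a product of operators on a fermionic Fock space. We estimate these operators in norm, uniformly in the volume, which solves the convergence problem of the form factor expansion for this model. We also obtain an interacting version of the generalized Fisher--Hartwig formula.
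\end{abstract}

\section{Introduction}
Critical lattice models in two dimensions are characterized by the power laws of their correlation functions. The best understood example is the uniform ensemble of non-intersecting lattice paths, or lozenge tilings. Let $\eta(p)$ be the indicator of the vertical edge at $p=(x,t)$, and let $\rho,\sigma$ be the densities of vertical and horizontal edges. The determinantal structure gives \cite{KOS}
\begin{equation}
\Cov(\eta(0),\eta(p))\sim-\frac1{2\pi^2}\Re\frac1{\xi^2}
+\frac{\cos2\pi(\rho x-\sigma t)}{2\pi^2|\xi|^2},\qquad \xi=\omega t-x,
\label{free}
\end{equation}
with a complex constant $\omega$. For interacting paths, the Luttinger liquid conjecture \cite{LP,Ha} replaces this by
\begin{equation}
\Cov(\eta(0),\eta(p))\sim-\frac1{2\pi^2\kappa^2}\Re\frac1{\xi^2}
+\sum_{\ell\ge1}a_\ell\,\frac{\cos2\pi\ell(\rho x-\sigma t)}{|\xi|^{2\ell^2/\kappa^2}}.
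\label{haldane}
\end{equation}
A single parameter $\kappa$ should thus govern the first amplitude and all the exponents.

For weak interactions, the first two terms and the relation between them have been proved by renormalization, for spin chains \cite{BM} and for interacting dimers \cite{GMT}. For integrable models at arbitrary coupling, the series and its amplitudes have been derived from form factors \cite{KKMST,SPCI,KM}. These derivations assume that the low-lying states dominate and that the limits can be exchanged. Recently the height function of the six vertex model at zero slope was shown to converge to the Gaussian free field \cite{DKLM,ADHLM,OAI}. Such convergence does not determine the oscillating terms in \eqref{haldane}. To our knowledge, the full expansion has not been proved for any interacting vertex model.

In this paper we prove it for the five vertex model, where each corner of a path has weight $r$. Noh and Kim \cite{NK} predicted the coupling constant of this model from its finite-size spectrum, and its thermodynamics was established in \cite{dGKW,KP}. We show that \eqref{haldane} holds with
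\begin{equation}
r^2=\frac{\sin\pi\kappa\rho\;\sin\pi\kappa\sigma}{\sin\pi\kappa(1-\rho)\,\sin\pi\kappa(1-\sigma)},
\qquad
a_\ell=\frac{2\sin^2\pi\ell\rho}{\kappa^2d_0^{2\ell^2/\kappa^2}}
\left(\frac{\mathsf G(1+\frac\ell\kappa)\mathsf G(1-\frac\ell\kappa)}{\sin(\pi\ell/\kappa)}\right)^2 .
\label{main}
\end{equation}
Here $\mathsf G$ is the Barnes function and $d_0$ is the elementary constant in \eqref{omega}. We obtain the corresponding expansion for any number of edges, with a separate error bound for each harmonic. There is no smallness condition on the interaction. There is one restriction: the distances between the rows of the points must be comparable to the distances between the points. For two points this allows every direction except the horizontal one.

Our starting point is the observation of Motegi and Sakai \cite{MS} that the wavefunctions are Grothendieck polynomials, whose Cauchy identity evaluates scalar products off shell (see also \cite{Bo}). We read the box in that identity as the event that the height takes a given value at a given point. We then integrate over a twist parameter instead of solving the Bethe equations, as Baik and Liu did for the periodic TASEP \cite{BL}. The appearance of free boson vertex operators among the low-lying form factors is an idea of \cite{KKMST,KM}. The new ingredients are operator norm estimates which are uniform in the size of the system, and a Poisson summation over heights which separates the harmonics. They also give the correlations of exponentials of the height. For free fermions this is the subject of \cite{BT,DIK,Du}.

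Section 2 defines the model and its Bethe roots. Section 3 derives an exact formula for the joint law of the heights, and Section 4 estimates the form factors in it. The exponentials of the height are treated in Section 5 and the edges in Section 6. Section 7 contains closing remarks.

\section{Five vertex model and Bethe roots}
A configuration is a family of integers $x_j(t)$, $j,t\in\mathbb Z$, with
$x_j(t)\le x_j(t+1)<x_{j+1}(t)$. The $j$th path occupies the vertical edge $(x_j(t),t)$ and then runs to the right until $x_j(t+1)$. Each nonzero jump creates two corners and has weight $r^2$. The height is defined by $h(x,t)=j$ if $x_j(t)<x\le x_{j+1}(t)$. We put
\[
\Phi(x,t)=\rho x-\sigma t,\qquad \bar h=h-\Phi,\qquad \beta=r^2-1\neq0,\qquad s=s(z)=1+\beta z .
\]
The liquid slopes \cite{dGKW} are those with
\[
\rho,\sigma>0,\qquad \tau:=1-\rho-\sigma>0,\qquad \rho\sigma<r^2(1-\rho)(1-\sigma).
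\]
If $r>1$ we choose the axes so that $\rho<1/2$. This is possible because the diagonal reflection exchanges $\rho$ and $\sigma$.

Write $[u]=\sin\pi\kappa u$. The ratios $[\rho]/[1-\sigma]$ and $[\sigma]/[1-\rho]$ increase with $\kappa$. Hence the first equation in \eqref{main} has a unique solution with $0<\kappa<1/\max(1-\rho,1-\sigma)$. We have $\kappa<2$, and $\kappa-1$ has the sign of $\beta$. Elementary trigonometry gives $\beta=-[1][\tau]/([1-\rho][1-\sigma])$ and
\begin{equation}
z_0:=\frac{[1-\sigma]}{[\tau]}e^{\ii\pi\kappa\rho},\qquad
1-z_0=-\frac{[\rho]}{[\tau]}e^{\ii\pi\kappa(1-\sigma)},\qquad
s(z_0)=-\frac{[\rho]}{[1-\rho]}e^{\ii\pi\kappa}.
\label{z0}
\end{equation}
With principal logarithms, define $q=\log z-\rho\log s$, $y=(1-\sigma)\log s-\log(1-z)$ and
\begin{equation}
\omega=y'(z_0)/q'(z_0),\qquad d_0=2|q'(z_0)|\,\Im z_0,\qquad \xi(x,t)=\omega t-x .
\label{omega}
\end{equation}

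Consider $N$ paths on a cylinder of circumference $L$, where $L\to\infty$ and $\rho_L=N/L\to\rho$. Throughout, $L$ is large and the constants $c,C$ do not depend on it. Set
\[
Q(z)=z^Ls^{-N},\qquad q_L=\log z-\rho_L\log s,\qquad R_Z=\{z:Q(z)=(-1)^{N-1}Z\}.
\]
The only critical point of $q_L$ is $z_c=-1/(\beta(1-\rho_L))$. Choose $Z_0>0$ such that
\begin{equation}
L^{-1}\log Z_0\to\Re q(z_0),\qquad \big|\log Z_0-\log|Q(z_c)|\big|\ge1 ,
\label{Z0}
\end{equation}
and let $\Gamma=\{|Q|=Z_0\}$.

The function $q_L$ is a Schwarz--Christoffel map from the upper half plane onto the strip $0<\Im q_L<\pi$ with a horizontal slit. The slit runs from $q_L(z_c)$ to $+\infty$, at height $\pi\rho_L$ if $r<1$ and $\pi(1-\rho_L)$ if $r>1$. By \eqref{z0}, $\Im q(z_0)=\pi\rho$. Therefore
$q_L(z(\vartheta))=L^{-1}\log Z_0+\ii\vartheta$ defines an analytic arc of $\Gamma$, with $z(-\vartheta)=\overline{z(\vartheta)}$ and $z(\pi\rho_L)\to z_0$. It is defined on a fixed interval $I'$ containing $[-\pi\rho,\pi\rho]$ in its interior. For $Z=Z_0e^{2\pi\ii\phi}$, the Fermi sea is
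\[
\Omega_\phi=\{z(2\pi(u+\phi)/L):u=-\tfrac{N-1}2,\dots,\tfrac{N-1}2\}\subset R_Z,\qquad \Omega=\Omega_0 .
\]

Let $\mathbb P_L$ be the measure on the infinite cylinder with the additional weight $b=(\prod_\Omega z)^{1/N}$ per horizontal edge. That is, $\mathbb P_L$ is the stationary Markov chain built from the Perron--Frobenius vectors of the transfer matrix. Let $\mathbb P$ be any weak limit point of $\mathbb P_L$. It is a translation invariant Gibbs measure in the plane, and \eqref{tail} below shows that its slope is $(\rho,\sigma)$.

The following facts are proved in Appendix A. Put $v=\log|s|$ and $v_F=v(z(\pi\rho_L))$.
\begin{lemma}\label{geometry}
\begin{enumerate}
\item $\Gamma$ meets $[0,\infty)$ only at $z(0)$. The arc $|\vartheta|\le\pi\rho_L$ is the part of $\Gamma$ where $\beta(v-v_F)\ge0$. We have $|v-v_F|\ge c\,\big||\vartheta|-\pi\rho_L\big|$ on $z(I')$, and $|v-v_F|\ge c$ on the rest of $\Gamma$.
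\item On $\Gamma$, $\Re y$ is a function of $v$, and $\sgn(\beta)\,d\,\Re y/dv\ge c$. In particular $\Im\omega>0$.
\item $\sum_{z\in R_Z}|Lq_L'(z)|^{-1}\le C$ for $|Z|=Z_0$.
\end{enumerate}
\end{lemma}

\section{Wavefunctions and scalar products}
We keep the labels of the paths, so that a state is a sequence with $x_j<x_{j+1}$ and $x_{j+N}=x_j+L$. The transfer matrix $T(x,x')$ is $r^{2\#\{1\le j\le N:\,x'_j>x_j\}}$ if $x_j\le x'_j<x_{j+1}$ for all $j$, and zero otherwise. For $A=\{z_1,\dots,z_N\}\subset R_Z$ and $s_i=s(z_i)$, define
\[
\psi_A(x)=\det\nolimits_N(z_i^{x_j}s_i^{-j}),\qquad
\bar\psi_A(x)=\det\nolimits_N(z_i^{-x_j}s_i^{j}),\qquad
\Lambda_A=\prod_{A}s\prod_{R_Z\setminus A}(1-z).
\]
Up to normalization, $\psi_A$ and $\bar\psi_A$ are the Grothendieck polynomial and its dual in \cite{MS}. The next statement is the five vertex version of a formula of \cite{BL}.

\begin{proposition}\label{complete}
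We have $T\psi_A=\Lambda_A\psi_A$, $\bar\psi_AT=\Lambda_A\bar\psi_A$ and
\begin{equation}
\oint_{|Z|=Z_0}\frac{dZ}{2\pi\ii Z}\sum_{A\subset R_Z,\,|A|=N}
\frac{\psi_A(x)\bar\psi_A(x')}{\prod_A Lzq_L'(z)}=\delta_{xx'} .
\label{resolution}
\end{equation}
\end{proposition}
\begin{proof}
Write $\widetilde Z=(-1)^{N-1}Z$. Applying $T$ replaces the column $c_j=z^{x_j}s^{-j}$ by $\frac{s}{1-z}(c_j-r^2c_{j+1})$, where $c_{N+1}=\widetilde Zc_1$. The eigenvalue is thus $(1-r^{2N}\widetilde Z)\prod_A\frac s{1-z}$. This equals $\Lambda_A$, because $1-r^{2N}\widetilde Z=\prod_{R_Z}(1-z)$. The reflection $x_j\mapsto-x_{N+1-j}$ transposes $T$ and gives the claim for $\bar\psi_A$.

Let $f(d,e)$ be the constant term of the Laurent series of $z^ds^{-e}$ at $0$. It vanishes unless $d\le0$, and for $e\le0$ it vanishes unless $d\ge e$. For small $Z$ all roots lie in a small annulus around $0$. Integrating $z^{d-1}s^{-e}Q/(Q-\widetilde Z)$ over its boundary gives
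\[
\sum_{z\in R_Z}\frac{z^ds^{-e}}{Lzq_L'}=\sum_{w\in\mathbb Z}\widetilde Z^{-w}f(d+wL,e+wN).
\]
The right side is a finite sum, and the identity extends to all $Z$ by rationality. By the Cauchy--Binet formula, the left side of \eqref{resolution} is therefore
$\sum_\pi\pm\prod_{j=1}^Nf(x_{\pi(j)}-x'_j,\pi(j)-j)$. Here $\pi$ runs over the bijections of $\mathbb Z$ with $\pi(j+N)=\pi(j)+N$ and $\sum_{j=1}^N(\pi(j)-j)=0$.

The identity contributes $\delta_{xx'}$. Any other $\pi$ has an index $j$ with $\pi(j)>j$. Since the net flux of $\pi$ across each cut is zero, there is $j'>j$ with $\pi(j')\le j$. A nonzero term would require $x_{\pi(j')}\ge x'_{j'}+\pi(j')-j'$. This implies $x_{\pi(j)}\ge x'_j+\pi(j)-j>x'_j$, so the term vanishes.
\end{proof}

The Cauchy identity for Grothendieck polynomials \cite[Theorem 5.3]{MS} states that, for arbitrary variables $z_i,z_i'$,
\begin{equation}
\sum_{0\le x_1<\dots<x_N<L}\det\nolimits_N(z_i^{-x_j}s_i^j)\det\nolimits_N({z'_i}^{x_j}{s'_i}^{-j})
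=\det\nolimits_N\left[\frac{Q(z'_j)/Q(z_i)-s_i/s'_j}{z'_j/z_i-1}\right].
\label{cauchy}
\end{equation}
For $z\in R_Z$, $z'\in R_{Z'}$ and $\zeta=Z'/Z$, the entry on the right is $z\big(\frac{\zeta-1}{z'-z}+\frac\beta{s'}\big)$. We therefore introduce the $R_Z\times R_{Z'}$ matrices
\[
U=\frac{\zeta-1}{L\sqrt{q_L'(z)}\sqrt{q_L'(z')}\,(z'-z)},\qquad
V=U+\frac{\beta}{L\sqrt{q_L'(z)}\sqrt{q_L'(z')}\,s'},
\]
with square roots continuous along $z(I')$. For $Z=Z'$, $U$ is the identity. The minors of $V$ factorize:
\begin{equation}
\det V_{AA'}=J\det U_{AA'},\qquad J=1+\frac{1-\prod_As/\prod_{A'}s'}{\zeta-1}.
\label{J}
\end{equation}
Indeed, write $\prod_i\frac{s_i-w}{s_i'-w}=1-\sum_j\frac{\gamma_j}{s_j'-w}$. Setting $w=s_i$ shows that the Cauchy matrix $1/(s_j'-s_i)$ sends $(\gamma_j)$ to $(1,\dots,1)$. Setting $w=0$ evaluates $\sum_j\gamma_j/s_j'$. The formula for a rank one perturbation of a determinant now gives \eqref{J}.

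By a Riemann sum and \eqref{z0},
\begin{equation}
\kappa_L:=\det V_{\Omega\Omega}=1+\sum_\Omega\frac{\beta}{Lsq_L'}\longrightarrow1+\frac{\arg s(z_0)}\pi=\kappa .
\label{gaudin}
\end{equation}

Take points $p_a=(x_a,t_a)$ with $t_1\le\dots\le t_m$, and write $\Delta p_a=p_{a+1}-p_a$. Let $k_a$ be such that $\Delta j_a=k_a+\Phi(\Delta p_a)$ is an integer. For $A\subset R_Z$ put
\[
W_a(A)=\Lambda_A^{\Delta t_a}Z^{\Delta j_a}\prod_Az^{-\Delta x_a}s^{\Delta j_a}.
\]
Let $\widehat W_a$ be the diagonal operator on $\wedge^N\ell^2(R_{Z_a})$ with entries $W_a(A)/W_a(\Omega)$. Let $\widehat V_a=\wedge^NV$ for the pair $(Z_{a-1},Z_a)$, where $Z_m=Z_0$.

\begin{theorem}\label{exact}
With all integrals taken over $|Z_a|=Z_0$,
\begin{multline}
\mathbb P_L\big(\bar h(p_{a+1})-\bar h(p_a)=k_a,\ 1\le a<m\big)\\
=\frac1{\kappa_L}\oint\prod_{a=1}^{m-1}\frac{dZ_a}{2\pi\ii Z_a}\,
\langle\Omega|\widehat V_1\widehat W_1\widehat V_2\cdots\widehat W_{m-1}\widehat V_m|\Omega\rangle .
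\label{law}
\end{multline}
\end{theorem}
\begin{proof}
Relabelling $x_j\to x_{j+1}$ multiplies $\psi_\Omega$ by $Z_0\prod_\Omega s=b^L$. Hence $b^{-\sum x_j}\psi_\Omega$ is an eigenvector of the unlabelled transfer matrix with edge weight $b$.

We claim that it is the Perron--Frobenius vector. Decrease $Z_0$ to $0$. The arc does not meet the slit, and the limit $1+\arg s/\pi$ in \eqref{gaudin} stays uniformly positive. By \eqref{cauchy} the eigenvector never vanishes. As $Z_0\to0$ it tends to a multiple of $\prod_{i<j}\sin(\pi(x_j-x_i)/L)>0$. Being the Perron--Frobenius vector is a closed condition along this deformation. It is also open, since it means a nonzero pairing with the positive left eigenvector. This proves the claim, and the same argument applies to $\bar\psi_\Omega$.

Let $1_a$ be the indicator of $h(p_a)=j_a$. The probability in \eqref{law} is thus
\[
\frac{\bar\psi_\Omega\,1_1T^{\Delta t_1}1_2\cdots T^{\Delta t_{m-1}}1_m\,\psi_\Omega}
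{\Lambda_\Omega^{t_m-t_1}\;\bar\psi_\Omega1_1\psi_\Omega}.
\]
Insert \eqref{resolution} next to each power of $T$. The event $h(x,t)=j$ says that $x\le x_{j+1}<\dots<x_{j+N}<x+L$. Shifting the labels by $j$ and the positions by $x$, we obtain from \eqref{cauchy}
\[
\bar\psi_A1_a\psi_{A'}=\frac{Z'^{-j_a}\prod_{A'}z^{x_a}s^{-j_a}}{Z^{-j_a}\prod_{A}z^{x_a}s^{-j_a}}
\prod_ALz\sqrt{q_L'}\,\prod_{A'}\sqrt{q_L'}\;\det V_{AA'} .
\]
The fractions and the eigenvalues combine into the $W_a$. The other products cancel against the denominators.
\end{proof}

\begin{lemma}\label{damping}
For fixed $p_a,k_a$, we have $W_a(\Omega_\phi)/W_a(\Omega)\to e^{2\pi\ii\kappa\phi k_a}$ locally uniformly in $\phi$. If $|\phi|\le\frac12$ and $|k_a|\le c\Delta t_a$, then for large $L$
\[
|W_a(A)/W_a(\Omega_\phi)|\le e^{-c\Delta t_a\,E(A)},\qquad E(A)=\sum_{A\triangle\Omega_\phi}|v-v_F| .
\]
\end{lemma}
\begin{proof}
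For smooth $f$ we have $\sum_{\Omega_\phi}f-\sum_\Omega f\to\phi(f(z_0)-f(\bar z_0))$. So the ratios of $\prod z$ and of $\prod s$ tend to $e^{2\pi\ii\phi\kappa\rho}$ and $e^{2\pi\ii\phi(\kappa-1)}$.

Next consider the logarithm of the ratio of $\prod_{R_Z\setminus\Omega_\phi}(w-z)$ to its value at $\phi=0$. Its $\phi$-derivative is analytic and bounded for $w$ near $[0,\infty)$, by parts 1 and 3 of Lemma~\ref{geometry}. For large $w$ the ratio of the products over all roots tends to $1$, so the logarithm tends to $-\phi\log\frac{w-z_0}{w-\bar z_0}$. By Vitali's theorem this also holds at $w=1$. With \eqref{z0} we get $\Lambda_{\Omega_\phi}/\Lambda_\Omega\to e^{2\pi\ii\phi\kappa\sigma}$, and the first claim follows.

At fixed $Z$, each element of $A$ contributes $\exp(-\Delta x_a\,q+\Delta t_a\,y+k_a\log s)$ to $W_a(A)$. On $\Gamma$, $\Re q$ is a constant plus $(\rho_L-\rho)v$. The second claim now follows from parts 1 and 2 of Lemma~\ref{geometry}.
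\end{proof}

\section{Form factors}
Fix a small $\delta>0$, put $M=L\delta$, and let $L$ be large depending on $\delta$. Write $N=N_++N_-$ with $|N_+-N_-|\le1$. Take $|\phi|\le\sqrt M$ and a pair of partitions $\lambda=(\lambda^+,\lambda^-)$ of total size $|\lambda|\le M$. The \emph{low-lying state} $A(\phi,\lambda)$ consists of the roots $z(2\pi(u+\phi)/L)$ with
\[
u=\tfrac{N+1}2-i+\lambda^+_i\quad(1\le i\le N_+),\qquad
u=-\tfrac{N+1}2+i-\lambda^-_i\quad(1\le i\le N_-).
\]
Different $(\phi,\lambda)$ give different states. If $\phi_*\in[-\frac12,\frac12]$ and $\phi-\phi_*\in\mathbb Z$, then
\[
\sum_{A\triangle\Omega_{\phi_*}}\big||\vartheta|-\pi\rho_L\big|=\frac{2\pi}L(|\lambda|+\phi^2-\phi_*^2).
\]
Together with Lemma~\ref{geometry}, this shows that every state with $E(A)\le c\delta$ is low-lying. Let $\mathcal V(\phi,\phi')$ be the matrix with entries $\det V_{A(\phi,\lambda),A(\phi',\lambda')}$, and put $\nu=\phi'-\phi$.

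Let $\mathcal F$ be the Hilbert space with the Schur functions as orthonormal basis \cite{Mac}, and let $H$ be the degree operator. Let $\mathsf a_{-j}$ be multiplication by the $j$th power sum and $\mathsf a_j$ its adjoint. We define
\begin{gather*}
\mathcal O_\nu=\exp\Big(\nu\sum_{j\ge1}\frac{\mathsf a_{-j}}j\Big)\exp\Big(-\nu\sum_{j\ge1}\frac{\mathsf a_j}j\Big),\\
\mathcal A(\alpha)=\frac{\sin\pi\alpha}{\kappa\sin(\pi\alpha/\kappa)}\,
\mathsf G\Big(1+\frac\alpha\kappa\Big)\mathsf G\Big(1-\frac\alpha\kappa\Big)d_0^{-\alpha^2/\kappa^2}.
\end{gather*}
The function $\mathcal A$ is entire and even, $\mathcal A(0)=1$, and it vanishes at the nonzero integers. Let $\Pi$ be the projection of $\mathcal F\otimes\mathcal F$ onto total degree at most $M$.

\begin{theorem}\label{form}
With constants independent of $\delta$, we have $\|\mathcal V(\phi,\phi')\|\le C(C\delta)^{\nu^2}$. For $\phi,\phi'$ in a fixed bounded set,
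\begin{equation}
\Big\|e^{-\ii\pi(N+1-\kappa)\nu}\mathcal V-\kappa\mathcal A(\kappa\nu)\Big(\frac{2\pi}L\Big)^{\nu^2}
\Pi(\mathcal O_{-\nu}\otimes\mathcal O_\nu)\Pi\Big\|\le\frac{C\delta^{1+\nu^2}}{\delta+|\nu|}.
\label{approx}
\end{equation}
\end{theorem}

The proof compares two Cauchy determinants entry by entry, in a norm that controls the resulting operator. We prepare two lemmas. The first one also controls the highly excited states. Fix an interval $I$ in the interior of $I'$ whose interior contains $[-\pi\rho,\pi\rho]$. Let $D$ be the diagonal matrix equal to $1$ on $z(I)$ and to a constant $\theta\in(0,1)$ on the other roots.

\begin{lemma}\label{bound}
If $\theta$ is small, then $\|\wedge^N(DV)\|\le C$ for all $|Z|=|Z'|=Z_0$.
\end{lemma}
\begin{proof}
Let $\mu(z)=|Lq_L'(z)|^{-1}$, which has bounded total mass. We first show that $\|U\|\le C_0$. A kernel of size $O(\sqrt{\mu(z)\mu(z')})$ has bounded Hilbert--Schmidt norm, so it suffices to consider $z,z'$ in one small disc.

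Away from $z_c$, up to such a kernel and signs, $U$ equals
\begin{equation}
\frac{\zeta-1}{L(q_L(z')-q_L(z))}=e^{\ii\pi\nu}\frac{\sin\pi\nu}{\pi(u'-u+\nu)},\qquad \zeta=e^{2\pi\ii\nu},\quad u'-u\in\mathbb Z.
\label{hilbert}
\end{equation}
This is a block of a unitary matrix on $\ell^2(\mathbb Z)$. Near $z_c$, use the coordinate $w$ with $q_L=q_L(z_c)+w^2$. The kernel \eqref{hilbert} is then multiplied by $\frac12(\sqrt{w'/w}+\sqrt{w/w'})$. By \eqref{Z0}, on each of the two branches $L|w|^2=|\gamma+2\pi\ii(u-u_0)|$ with real $\gamma,u_0$ and $|\gamma|\ge1$. So $|w|^{\pm1}$ are discrete $A_2$ weights with uniform constants. The discrete Hilbert transform is bounded on $\ell^2$ with such weights \cite{HMW}. For $|\nu|\le\frac12$, the kernel \eqref{hilbert} differs from a bounded multiple of it by $O((1+|u-u'|)^{-2})$, which is bounded on these spaces too. Hence $\|U\|\le C_0$.

Now take smooth functions on $\Gamma$ with $\chi_1^2+\chi_2^2=1$, where $\chi_2=0$ on $z(I)$ and $\chi_1$ is supported inside $z(I')$. Suppose a kernel is smooth and compactly supported along $z(I')$ in one variable, uniformly in the other. Its Fourier series is an absolutely convergent sum of rank one kernels, so it has bounded trace norm for the weight $\mu$. Each commutator $[\chi_i,U]$ is a sum of two such kernels. On $z(I')$, $U$ differs from the contraction $U_1$ in \eqref{hilbert} by $L^{-1}$ times a smooth kernel. Also $V-U$ has rank one and bounded norm. Therefore
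\[
DV=\chi_1(DU_1)\chi_1+\chi_2(\theta U)\chi_2+S,\qquad\|S\|_1\le C .
\]
If $\theta C_0\le1$, the sum of the first two terms is a contraction, by the Cauchy--Schwarz inequality. The $i$th singular value of $DV$ then exceeds $1$ by at most that of $S$. So $\|\wedge^N(DV)\|\le e^{\|S\|_1}$.
\end{proof}

\begin{lemma}\label{vertex}
Let $h_l(\nu)=\nu(\nu+1)\cdots(\nu+l-1)/l!$. For partitions with at most $n$ parts, put $l_i=\lambda_i+n-i$ and $l_i'=\lambda_i'+n-i$. Then
\begin{equation}
\langle\lambda|\mathcal O_\nu|\lambda'\rangle=\prod_{i=1}^nh_{l_i}(1+\nu)h_{l_i'}(1-\nu)\,
\det\nolimits_n\Big[\frac\nu{l_i-l_j'+\nu}\Big].
\label{element}
\end{equation}
For real $\nu$ and $0<\varepsilon\le1$,
\begin{equation}
\|e^{-\varepsilon H}\mathcal O_\nu e^{-\varepsilon H}\|\le(C/\varepsilon)^{\nu^2/2}.
\label{smear}
\end{equation}
\end{lemma}
\begin{proof}
By the Jacobi--Trudi and Cauchy--Binet formulae, the matrix element is the determinant of $\sum_{k\ge0}h_{l_i-k}(\nu)h_{l_j'-k}(-\nu)$. This sum telescopes, because $(l-l'+\nu)h_l(\nu)h_{l'}(-\nu)$ is the increment of $\nu h_l(1+\nu)h_{l'}(1-\nu)$ from $(l-1,l'-1)$ to $(l,l')$. This gives \eqref{element}.

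The operator in \eqref{smear} is a tensor product over $j$ of
$u^{\mathsf b^*\mathsf b}e^{\gamma\mathsf b^*}e^{-\gamma\mathsf b}u^{\mathsf b^*\mathsf b}$. Here $[\mathsf b,\mathsf b^*]=1$, $\gamma=\nu/\sqrt j$ and $u=e^{-\varepsilon j}$. The middle product is $e^{\gamma^2/2}$ times a unitary, and we use this for $j\le1/\varepsilon$. For $j>1/\varepsilon$ we use
$\|u^{\mathsf b^*\mathsf b}e^{\pm\gamma\mathsf b^*}\|^2=e^{\gamma^2u^2/(1-u^2)}$. This holds because $e^{u\gamma\mathsf b^*}u^{2\mathsf b^*\mathsf b}e^{u\gamma\mathsf b}$ is that constant times a unitary displacement of $u^{2\mathsf b^*\mathsf b}$. Multiplying the bounds gives \eqref{smear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{form}]
For a function $\Theta(\lambda,\lambda')$, let $\|\Theta\|_*$ be the infimum of $\sum_i\sup|f_i|\sup|g_i|$ over decompositions $\Theta=\sum_if_i(\lambda)g_i(\lambda')$. This norm is submultiplicative. Entrywise multiplication by $\Theta$ increases the operator norm by at most the factor $\|\Theta\|_*$.

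Regard sets of roots as counting measures in $\vartheta$, and put
\[
\mathsf n=A(\phi,\lambda)-\Omega_\phi,\quad \mathsf n'=A(\phi',\lambda')-\Omega_{\phi'},\quad
\mathsf m_0=\Omega_{\phi'}-\Omega_\phi,\quad\mathsf m=\mathsf m_0+\mathsf n'-\mathsf n .
\]
Then $|\mathsf n(f)|,|\mathsf n'(f)|\le2\pi\delta\|f'\|_\infty$ and $|\mathsf m_0(f)|\le2\pi|\nu|\|f'\|_\infty$. Expanding a smooth function $F$ of two variables in a Fourier series, we get
\begin{equation}
\|(\mathsf m\otimes\mathsf m-\mathsf m_0\otimes\mathsf m_0)(F)\|_*\le C(1+|\nu|)\delta .
\label{mult}
\end{equation}
Take $F=\log\frac{z(\vartheta)-z(\vartheta')}{\vartheta-\vartheta'}$. Since $dz/d\vartheta=\ii/q_L'$, the product formula for Cauchy determinants gives
\[
\det U_{AA'}=e^{\frac12(\mathsf m\otimes\mathsf m)(F)}e^{\ii\pi N\nu}
\det\nolimits_N\Big[\frac{\sin\pi\nu}{\pi(u_j'-u_i+\nu)}\Big].
\]
For $\lambda=\lambda'=\emptyset$, the last determinant is
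$\mathcal G_N(\nu)=\prod_{d\ge1}(1-\nu^2/d^2)^{\min(d,N)}$.

In general, divide the roots into the right group of $N_+$ and the left group of $N_-$. The determinant is the product of the Cauchy determinants of the two groups and a cross factor. The modulus of the cross factor is $\exp(\mathsf m^+\otimes\mathsf m^-)(\log|\vartheta-\vartheta'|)$, where $\mathsf m^\pm$ are the two parts of $\mathsf m$. Its sign does not depend on $\lambda,\lambda'$. After division by its value at $\lambda=\lambda'=\emptyset$, each remaining term pairs a measure near one Fermi point with a measure on the opposite half of the arc. The logarithm is smooth there, so the bound \eqref{mult} applies.

For the two groups we use \eqref{element}. Only parts with $l\ge cL$ move, and $h_{l+1}(1\pm\nu)/h_l(1\pm\nu)=1\pm\nu/(l+1)$. So each product of $h$'s differs from its vacuum value by a factor $e^{O(|\nu|\delta)}$, which depends on $\lambda$ alone or on $\lambda'$ alone. With \eqref{J} we arrive at
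\begin{equation}
\mathcal V_{\lambda\lambda'}=e^{\ii\pi N\nu}\mathcal G_N(\nu)\,e^{\frac12(\mathsf m_0\otimes\mathsf m_0)(F)}\,
Je^{\Theta}\,\langle\lambda|\mathcal O_{-\nu}\otimes\mathcal O_\nu|\lambda'\rangle,
\quad\|\Theta\|_*\le C(1+|\nu|)\delta .
\label{factor}
\end{equation}

We estimate the factors for $|\nu|\le2\sqrt M$. Clearly $|(\mathsf m_0\otimes\mathsf m_0)(F)|\le C\nu^2$. Since $J=1+(1-e^{-\mathsf m(\log s)})/(\zeta-1)$, we have
\[
\|J\|_*\le1+C(|\nu|+\delta)e^{C|\nu|}/|\zeta-1| .
\]
In $\mathcal G_N$, bound $|1-\nu^2/d^2|$ by $\nu^2/d^2$ for $d\le|\nu|$, and by $e^{-\nu^2/d^2}$ otherwise. This gives
\[
|\mathcal G_N(\nu)|\le C\big(C(1+|\nu|)/N\big)^{\nu^2}.
\]
For $|\nu|\ge\frac12$ the same bound holds for $\mathcal G_N(\nu)/(\zeta-1)$, because one factor vanishes at the nearest nonzero integer. Finally, \eqref{smear} with $\varepsilon=(1+|\nu|)/M$ gives
\[
\|\Pi(\mathcal O_{-\nu}\otimes\mathcal O_\nu)\Pi\|\le e^{2+2|\nu|}\big(CM/(1+|\nu|)\big)^{\nu^2}.
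\]
The first claim follows for $|\nu|\ge\delta$. For $|\nu|<\delta$ both claims follow from Lemma~\ref{bound} and the last bound, since $D=1$ on the roots of low-lying states.

For bounded $\phi,\phi'$ we have $\mathsf m_0(f)\to\nu(f(\pi\rho)-f(-\pi\rho))$. The symmetry of the arc and the Weierstrass product for $\mathsf G$ give
\[
e^{\frac12(\mathsf m_0\otimes\mathsf m_0)(F)}\to(2\pi\rho/d_0)^{\nu^2},\qquad
N^{\nu^2}\mathcal G_N(\nu)\to\mathsf G(1+\nu)\mathsf G(1-\nu).
\]
The second limit is locally uniform in the complex plane. Moreover
\[
\Big\|J-e^{\ii\pi(1-\kappa)\nu}\frac{\sin\pi\kappa\nu}{\sin\pi\nu}\Big\|_*\le\frac{C\delta}{|\zeta-1|}.
\]
The poles at nonzero integers are again absorbed by $\mathcal G_N$. Substitution in \eqref{factor} proves \eqref{approx}.
\end{proof}

\section{Electric correlation functions}
Fix $m\ge2$ and $\gamma>0$, and let
\[
\mathcal U_n=\{p\in(\mathbb R^2)^m:\ |p_a|\le n,\ t_{a+1}-t_a\ge\gamma n\}.
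\]
A vector is \emph{neutral} if its entries sum to zero. We write $\xi_a=\xi(p_a)$ and $|\alpha|^2=\sum\alpha_a^2$, and $\partial^j$ stands for any derivative of order $j$. Put
\[
\mathcal C(\alpha;p)=\prod_a\mathcal A(\alpha_a)\prod_{a<b}|\xi_a-\xi_b|^{2\alpha_a\alpha_b/\kappa^2}.
\]

\begin{theorem}\label{electric}
Fix $R,\epsilon>0$. There are a finite set $\mathcal L$ of neutral integer vectors and smooth functions $\mathcal R_n$ such that, for lattice points $p\in\mathcal U_n$ and neutral $\alpha\in[-1,1]^m$,
\begin{equation}
\mathbb E\,e^{2\pi\ii\sum\alpha_a\bar h(p_a)}
=\sum_{\ell\in\mathcal L}e^{2\pi\ii\sum\ell_a\Phi(p_a)}(\mathcal C+\mathcal R_n)(\alpha+\ell;p)+O(n^{-R}).
\label{FH}
\end{equation}
The formula may be differentiated up to $R$ times in $\alpha$. For $i,j\le R$, all $p\in\mathcal U_n$ and all arguments $\alpha'=\alpha+\ell$ that occur,
\[
|\partial_{\alpha'}^i\partial_p^j\mathcal R_n(\alpha';p)|\le Cn^{-|\alpha'|^2/\kappa^2-1-j+\epsilon}.
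\]
\end{theorem}

The set $\mathcal L$ can be taken to be any sufficiently large box of neutral integer vectors. We first prove \eqref{FH} with a cutoff on the heights. The resulting formula then shows that the cutoff can be removed.

\begin{proof}
Let $B$ be large, $K=n^{\epsilon'}$ with $\epsilon'$ small, and $\delta=K/n$. Exponents in factors $K^C$ will depend on $m,B,R$ only. For each $n$ we take $L$, along the sequence defining $\mathbb P$, so large that the errors due to finite $L$ are smaller than all the bounds below. Let $|k_a|\le2K$.

\emph{Step 1. Reduction to low-lying states.}
In \eqref{law}, write $\widehat W_a\widehat V_{a+1}=(\widehat W_a\widehat D^{-1})(\widehat D\widehat V_{a+1})$ with $\widehat D=\wedge^ND$, and note that $\langle\Omega|\widehat D=\langle\Omega|$. The operators $\widehat D\widehat V_a$ are bounded by Lemma~\ref{bound}. Each root outside $z(I)$ contributes at least $c$ to $E(A)$. So by Lemma~\ref{damping}, the entries of $\widehat W_a\widehat D^{-1}$ are at most $2e^{-cnE(A)}$. Restricting all intermediate states to low-lying ones therefore costs $O(e^{-cK})$.

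The integral over $Z_a$ and the sum over states become $\int_{|\phi_a|\le\sqrt M}d\phi_a\sum_\lambda$. Put $\phi_0=\phi_m=0$ and $\nu_a=\phi_a-\phi_{a-1}$, so that $\nu$ is neutral. Let $\chi(\nu)$ be a smooth cutoff, equal to $1$ on $[-B,B]^m$ and supported in $[-B-1,B+1]^m$. By Theorem~\ref{form}, inserting it costs $O(\delta^{B^2})$. By Lemma~\ref{damping}, the probability under $\mathbb P$ of the increments $k_a$ is
\begin{equation}
\frac1\kappa\int\chi(\nu)\,e^{2\pi\ii\kappa\sum\phi_ak_a}\mathcal Q(\phi;p,k)\,d\phi+O(\delta^{B^2}),
\qquad\mathcal Q=\langle\emptyset|\mathcal V_1\mathcal W_1\cdots\mathcal W_{m-1}\mathcal V_m|\emptyset\rangle .
\label{local}
\end{equation}
Here $\mathcal V_a=\mathcal V(\phi_{a-1},\phi_a)$, and $\mathcal W_a$ is diagonal with entries
$\exp\mathsf n(-\Delta x_a\,q+\Delta t_a\,y+k_a\log s)$. This defines $\mathcal Q$ for real $p$ and $k$ as well.

\emph{Step 2. Evaluation of $\mathcal Q$.}
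The measure $\mathsf n$ describes displacements of total size at most $2\pi\delta$, within $C\delta$ of the Fermi points. Hence $\mathsf n(\log s)=O(\delta)$ and
\[
\mathsf n(q)=\frac{2\pi\ii}L(|\lambda^+|-|\lambda^-|)+O(\delta^2),\qquad
\mathsf n(y)=\frac{2\pi\ii}L(\omega|\lambda^+|-\bar\omega|\lambda^-|)+O(\delta^2).
\]
So on the range of $\Pi$, $\mathcal W_a$ is within $O(K^2/n)$ of the contraction $w_a^H\otimes\bar w_a^H$, where $w_a=e^{2\pi\ii(\xi_{a+1}-\xi_a)/L}$. Each derivative in $p$ gains a factor $\delta$ in the operators and in their difference. Each derivative of $\mathcal W_a$ in $k$ also gains a factor $\delta$.

Replace the $\mathcal W_a$ by these contractions, and the $\mathcal V_a$ by \eqref{approx}, one at a time. The phases in \eqref{approx} cancel by neutrality. The projections $\Pi$ can then be removed at a cost $O(e^{-cK})$, also after differentiation. Indeed, $|w_a|\le e^{-cn/L}$, and by \eqref{smear} the operator $L^{-\nu^2}\mathcal O_{-\nu}\otimes\mathcal O_\nu$ is bounded once we multiply it by $e^{-H/L}\otimes e^{-H/L}$ on both sides. Commuting the exponentials in $\mathcal O_\nu$ gives
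\[
\Big(\frac{2\pi}L\Big)^{|\nu|^2}\prod_{a<b}|1-w_a\cdots w_{b-1}|^{2\nu_a\nu_b}
\longrightarrow\prod_{a<b}|\xi_a-\xi_b|^{2\nu_a\nu_b},
\]
because $2\sum_{a<b}\nu_a\nu_b=-|\nu|^2$. We conclude that $\mathcal Q=\kappa^m\mathcal C(\kappa\nu;p)+\mathcal E$. For $j\le R$ and every $i$, the remainder satisfies
\begin{equation}
|\partial_k^i\partial_p^j\mathcal E|\le C_iK^{C-i}n^{-|\nu|^2-1-j}\Big(1+\sum_a\frac1{\delta+|\nu_a|}\Big).
\label{remainder}
\end{equation}

\emph{Step 3. Summation over heights.}
Let $g$ be smooth with $0\le g\le1$, equal to $1$ on $[-1,1]^{m-1}$ and supported in $[-2,2]^{m-1}$. With $f_a=\alpha_1+\dots+\alpha_a$ we have $\sum\alpha_a\bar h(p_a)=-\sum f_ak_a$. Apply the Poisson formula to the sum of \eqref{local} over $k_a\in\mathbb Z-\Phi(\Delta p_a)$. It gives
\begin{equation}
\mathbb E\big[g(k/K)e^{2\pi\ii\sum\alpha_a\bar h(p_a)}\big]
=\sum_{\ell\text{ neutral}}e^{2\pi\ii\sum\ell_a\Phi(p_a)}\mathcal I(\alpha+\ell;p)+O(K^Cn^{-B^2}),
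\label{poisson}
\end{equation}
where
\[
\mathcal I(\alpha;p)=\frac1\kappa\iint g(k/K)\chi(\nu)\,e^{2\pi\ii\sum(\kappa\phi_a-f_a)k_a}\mathcal Q\,d\phi\,dk .
\]
Call a term negligible if it is $O(n^{-i}(1+|\alpha|)^{-i})$ for every $i$, together with its derivatives of order at most $R$ in $\alpha$ and in $p$.

The $i$th derivatives of $\chi(\nu)\mathcal C(\kappa\nu;p)$ in $\phi$ are $O(\log^in)$. By Fourier inversion, the main term of $\mathcal Q$ thus contributes $\chi(\alpha/\kappa)\mathcal C(\alpha;p)$ to $\mathcal I$, up to a negligible term.

For $\mathcal E$, integrate by parts in $k$ using \eqref{remainder}. The region $|\kappa\phi-f|>K^{-1/2}$ is negligible. In the remaining region $n^{-|\nu|^2}\le Cn^{-|\alpha|^2/\kappa^2}$, and the last factor of \eqref{remainder} has integral $O(\log n)$. A derivative in $\alpha$ costs a factor $K$. Hence, for $i,j\le R$ and up to a negligible term,
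\begin{equation}
\big|\partial_\alpha^i\partial_p^j\big(\mathcal I-\chi(\alpha/\kappa)\mathcal C\big)\big|\le CK^Cn^{-|\alpha|^2/\kappa^2-1-j}.
\label{sector}
\end{equation}

\emph{Step 4. Removal of the cutoff.}
Take $m=2$ and $\alpha=0$ in \eqref{poisson}. Since $\mathcal C(0;p)=1$ and $\mathcal C(\ell;p)=0$ for $\ell\ne0$, we get $\mathbb E\,g(k/K)=1+O(K^C/n)$. So for every small $\epsilon'$ and all lattice points $(p_1,p_2)\in\mathcal U_n$,
\[
\mathbb P\big(|\bar h(p_1)-\bar h(p_2)|>2n^{\epsilon'}\big)\le Cn^{-1/2}.
\]
Now let $|p|,|p'|\le n$ be arbitrary. Compare both heights with the height at $(0,n^{2i})$, using this bound at scale $n^{2i}$ with exponent $\epsilon'/(4i)$. For every $i$ we obtain
\begin{equation}
\mathbb P\big(|\bar h(p)-\bar h(p')|>n^{\epsilon'}\big)\le C_in^{-i}.
\label{tail}
\end{equation}
Since $|k_a|\le Cn$ always, $g$ can be removed from \eqref{poisson}, also after differentiation in $\alpha$.

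Finally let $\mathcal L$ consist of the neutral $\ell$ with all $|\ell_a|\le\kappa B-1$, and put $\mathcal R_n=\mathcal I-\mathcal C$. By \eqref{sector}, the other terms of \eqref{poisson} are $O(K^Cn^{-(B-2/\kappa)^2})$. Choose $B$ large and then $\epsilon'$ small.
\end{proof}

\section{Edge correlation functions}
For $\mathbf e_a\in\{(1,0),(0,1)\}$, put $X_a=\bar h(p_a+\mathbf e_a)-\bar h(p_a)$. In the first case $X_a=\eta(p_a)-\rho$. In the second case $X_a$ is $\sigma$ minus the indicator of a horizontal edge. For a neutral integer vector $\ell$, define
\[
\mathcal M_\ell(p)=\prod_a\mathcal D_a\prod_{a<b}|\xi_a-\xi_b|^{2(\ell_a+\alpha_a)(\ell_b+\alpha_b)/\kappa^2}\bigg|_{\alpha=0},
\]
where
\[
\mathcal D_a=\frac1{2\pi\ii}\times
\begin{cases}
(\mathbf e_a\cdot\nabla_{p_a})\,\partial_{\alpha_a}&(\ell_a=0),\\
(e^{2\pi\ii\ell_a\Phi(\mathbf e_a)}-1)\,\mathcal A'(\ell_a)&(\ell_a\ne0).
\end{cases}
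\]
This is a free boson correlation function, with a current at $p_a$ if $\ell_a=0$ and a vertex operator otherwise. It is homogeneous of degree $-\Delta_\ell$, where
$\Delta_\ell=\#\{a:\ell_a=0\}+|\ell|^2/\kappa^2$.

\begin{theorem}\label{edges}
Fix $R,\epsilon>0$. For every sufficiently large box $\mathcal L$ of neutral integer vectors, there are smooth functions $\mathcal R_{n,\ell}$ on $\mathcal U_n$ such that, at lattice points,
\[
\mathbb E\prod_{a=1}^mX_a=\sum_{\ell\in\mathcal L}e^{2\pi\ii\sum\ell_a\Phi(p_a)}\big(\mathcal M_\ell+\mathcal R_{n,\ell}\big)(p)+O(n^{-R}),
\]
and $|\partial_p^j\mathcal R_{n,\ell}|\le Cn^{-\Delta_\ell-1-j+\epsilon}$ for $j\le R$.
\end{theorem}
\begin{proof}
Let $\mathsf d_a$ be the difference operator $p_a\to p_a+\mathbf e_a$, and fix a neutral $\alpha$ with no zero entry. Every monomial that misses one of the points is annihilated by $\mathsf d_1\cdots\mathsf d_m$. Therefore
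\[
\mathsf d_1\cdots\mathsf d_m\Big(\sum_a\alpha_a\bar h(p_a)\Big)^m=m!\prod_a\alpha_aX_a .
\]
We evaluate the left side by differentiating \eqref{FH} $m$ times at $0$ in the direction $\alpha$. For this we use Theorem~\ref{electric} with $R+m+1$ in place of $R$, on a slightly larger domain.

Consider the harmonic $\ell$. If $\ell_a=0$, then $\mathsf d_a$ acts on its smooth coefficient as $\mathbf e_a\cdot\nabla_{p_a}$, up to second derivatives. If $\ell_a\ne0$, it acts as multiplication by $e^{2\pi\ii\ell_a\Phi(\mathbf e_a)}-1$, up to first derivatives. These corrections, and the terms from $\mathcal R_n$, satisfy the stated bound.

It remains to treat the part of degree $m$ in the Taylor series of $\mathcal C(\ell+\alpha;p)$. Take a monomial that does not contain $\alpha_a$. Its coefficient is zero if $\ell_a\ne0$, because $\mathcal A(\ell_a)=0$. It is independent of $p_a$ if $\ell_a=0$. So only $\alpha_1\cdots\alpha_m$ contributes. Since $\mathcal A(0)=1$ and $\mathcal A'(0)=0$, its contribution is $\mathcal M_\ell$.
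\end{proof}

For two vertical edges, $\mathcal M_0=-(2\pi^2\kappa^2)^{-1}\Re\xi^{-2}$ and
\[
\mathcal M_{(\ell,-\ell)}=\pi^{-2}\sin^2(\pi\ell\rho)\,\mathcal A'(\ell)^2|\xi|^{-2\ell^2/\kappa^2}.
\]
Theorem~\ref{edges} is then the expansion \eqref{haldane}, with the amplitudes \eqref{main}. The anomalous exponent can be read off directly in both regimes.

\begin{corollary}
Let $\mathcal K(p)=\Cov(\eta(0),\eta(p))$, and let $p\to\infty$ with $|t|\ge\gamma|x|$.
\begin{enumerate}
\item If $r>1$, then $\frac12<2/\kappa^2<2$, $a_1>0$ and
\[
\mathcal K(p)=a_1\frac{\cos2\pi\Phi(p)}{|\xi|^{2/\kappa^2}}+O\big(|p|^{-2}+|p|^{-1-2/\kappa^2+\epsilon}\big).
\]
\item If $r<1$, then $\mathcal K(p)=-(2\pi^2\kappa^2)^{-1}\Re\xi^{-2}+o(|p|^{-2})$. Let $\mathsf L$ be the centred second difference in $x$, and let $j>\kappa^{-2}-1$ be an integer. Then
\[
\mathsf L^j\mathcal K(p)=(-4\sin^2\pi\rho)^j\,a_1\frac{\cos2\pi\Phi(p)}{|\xi|^{2/\kappa^2}}+o\big(|p|^{-2/\kappa^2}\big).
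\]
Here $a_1>0$ unless $1/\kappa$ is an integer.
\end{enumerate}
\end{corollary}
\begin{proof}
Compare the degrees in Theorem~\ref{edges}. The operator $\mathsf L^j$ gains a factor $|p|^{-2j}$ on the harmonic $\ell=0$. To leading order it multiplies the first harmonic by $(2\cos2\pi\rho-2)^j$. The zeros of $\mathsf G(1-\nu)$ are the positive integers, and the zero at $\nu=k$ has order $k$.
\end{proof}

\begin{example}
Formally set $r=1$. Then $\kappa=1$ and $d_0=2\sin\pi\rho$. The zeros of $\mathsf G$ remove all harmonics with $\ell\ge2$. Since $\mathsf G(1-\nu)/\sin\pi\nu\to1/\pi$ as $\nu\to1$, we find $a_1=1/(2\pi^2)$, in agreement with \eqref{free}.
\end{example}

\section{Conclusion}
We have proved the Luttinger liquid expansion of the edge correlations of the five vertex model at all couplings, with explicit exponents and amplitudes. The angle $\pi\kappa$ is the angle $\theta$ of \cite{KP}, where the Hessian determinant of the surface tension is shown to be $\theta^4/\pi^2$. The exponent $2/\kappa^2$ is therefore $2\pi$ divided by the square root of this determinant, which is the thermodynamic relation predicted in \cite{Ha}.

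Our proof uses the damping produced by the transfer matrix, so it does not cover points in a common row. It applies to every limit point of the cylinder measures, but we have not shown that the limit point is unique. Correlations of path endpoints would require a bordered form of \eqref{cauchy}, and a version of Lemma~\ref{bound} for a twist that depends on $z$.

\section*{Appendix A}
We prove Lemma~\ref{geometry}. On $\Gamma$ we have $|z|=\varrho e^{\rho_Lv}$, where $\varrho=Z_0^{1/L}$.

A point of the closed upper half plane is determined by $|z|$ and $|s|$. So $v$ is injective on the upper half of $\Gamma$. The triangle inequality $\beta(1+\beta|z|-|s|)\ge0$ is an equality at $z(0)$, and it shows that $\beta v$ is maximal there. In the upper half plane,
\[
\frac{dv}{d\vartheta}=-\Im\frac{\beta z}{1+(1-\rho_L)\beta z}\ne0 .
\]
Moreover $|Q|$ increases from $0$ to $\infty$ on the part of the positive axis where $s>0$. If $r<1$, then $|Q|\ge|Q(z_c)|>Z_0$ on the rest of that axis. These facts give part 1.

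For part 3, note that $q_L'$ is bounded below on $\Gamma$ away from $z_c$. Near $z_c$ we have $|q_L'|\asymp|q_L-q_L(z_c)|^{1/2}$. By \eqref{Z0}, the sum is at most $C+CL^{-1/2}\sum_{|u|\le L}(1+|u|)^{-1/2}\le C$.

For part 2, use $\beta|1-z|^2=r^2+\beta r^2|z|^2-|s|^2$. It expresses $Y=e^{-2\Re y}=|1-z|^2|s|^{2\sigma-2}$ as a function of $v$, and
\[
-\frac\beta2|s|^{2-2\sigma}\frac{dY}{dv}=r^2(1-\sigma)+\sigma|s|^2+\beta r^2(1-\rho_L-\sigma)|z|^2 .
\]
It suffices to bound the right side below by a positive constant. This is clear if $\beta>0$.

Let $\beta<0$, so that $\kappa<1$. By continuity we may replace $\rho_L$ by $\rho$ and $\Gamma$ by the level curve through $z_0$. We need $(1-\rho)P_1+\rho P_2>\tau$, where
\[
P_1=\frac{1-\sigma}{(1-\rho)|\beta||z|^2},\qquad P_2=\frac{\sigma|s|^2}{\rho r^2|\beta||z|^2}.
\]
The arithmetic mean is at least $P_1^{1-\rho}P_2^\rho$, which is constant on the level curve. We evaluate it at $z_0$ by \eqref{z0}. With $f(u)=\log([u]/u)$, the logarithm of $P_1^{1-\rho}P_2^\rho/\tau$ equals
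\[
\big\{f(\tau)-(1-\rho)f(1-\sigma)-\rho f(-\sigma)\big\}+\big\{(1-\rho)f(1-\rho)+\rho f(\rho)-f(1)\big\}.
\]
The function $f$ is even and concave on $[-1,1]$, and strictly decreasing on $[0,1]$. The first bracket is nonnegative because $\tau=(1-\rho)(1-\sigma)-\rho\sigma$. The second is positive.

Finally, $\Im\omega$ is the limit of $-d\,\Re y/d\vartheta$ at $\vartheta=\pi\rho_L$. It is positive by the bound just proved, since $\beta\,dv/d\vartheta<0$ there. \qed

\end{document}
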